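# Learning Arbitrary One-Hidden-Layer Networks from a Gaussian Random Walk in Fully Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Positive linear combinations of ReLUs were recently shown to be learnable in fully polynomial time from independent Gaussian examples. Under lattice assumptions, that result cannot be extended to general one-hidden-layer networks or to arbitrary labels. We show that both obstacles disappear when the examples are correlated in time, even though the learner has no control over them. Suppose the inputs form a stationary Gaussian random walk on $\mathbb R^d$ with step correlation $\rho$. We agnostically learn one-hidden-layer networks with any width, signs, biases and Lipschitz activations, to accuracy $\epsilon$ relative to the total output weight, in time
$$\mathrm{poly}\big(d,1/\epsilon,1/(1-\rho)\big)\cdot\rho^{-O(1/\epsilon^2)}.$$
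This is fully polynomial at $\rho=1-\epsilon^2$, and polynomial in $d$ for all fixed $\rho\in(0,1)$ and $\epsilon$. The same bound holds for learning halfspaces to error $\mathrm{opt}+\epsilon$. The exponent $2$ in the threshold $1-\rho\approx\epsilon^2$ is optimal under LWE, and a low-degree lower bound matches the exponential factor for all $\rho\ge1/2$.

Technically, we show that pairs of examples at a suitable lag supply the positive semidefinite structure that earlier algorithms obtained from positive coefficients. We combine this with an estimator for Hermite tensors whose variance does not grow with the degree. The method also learns thresholds of parities from a random walk on the hypercube in polynomial time.

## 1 Introduction

Which neural networks can be learned efficiently from data that the learner merely observes? For independent Gaussian examples, Diakonikolas, Diakonikolas, Wang and Zarifis [DDWZ26] recently gave a $\mathrm{poly}(d,k,1/\epsilon)$-time algorithm for positive linear combinations of $k$ bias-free ReLUs; see also Zheng [Zhe26]. They present this class as a step towards more general networks.

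With independent examples, there is little room to go further. Negative coefficients lead to super-polynomial lower bounds for correlational statistical query algorithms [DKKZ20, GGJKK20]. Networks with signs and biases are cryptographically hard to learn under polynomially small noise [LZZ24]. With arbitrary labels, a single ReLU or halfspace is already hard [DKR23].

Query access helps: it gives agnostic learners for width-$k$ networks that run in time $\mathrm{poly}(d)2^{\mathrm{poly}(k/\epsilon)}$ [DKKTZ24]. But queries let the learner choose its inputs. Data recorded from an evolving system offers no such choice, although consecutive inputs resemble each other. The standard model for such data is the *random-walk model*, in which DNF formulas are efficiently learnable [BMOS05]. This leads to the following question.

> *Can a passive learner, watching a Gaussian random walk, learn every one-hidden-layer network in fully polynomial time? How much correlation does it need?*

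*We show that it can, even with arbitrary labels, and we determine the correlation required.*

### 1.1 Problem Formulation and Main Results

**Definition 1.1 (Networks).** The class $\mathcal N_{B,r}$ consists of the finite sums $g=\sum_i g_i$ in which each $g_i:\mathbb R^d\to\mathbb R$ is Lipschitz and depends only on the projection of $x$ to some subspace of dimension at most $r$, and
$$\sum_i\big(\mathbf E_{x\sim N(0,I)}\|\nabla g_i(x)\|^2\big)^{1/2}\le B.$$
We write $\mathcal N_B=\mathcal N_{B,1}$.

The class $\mathcal N_B$ contains every network $c+\sum_i a_i\sigma_i(w_i\cdot x+b_i)$ with unit vectors $w_i$, $1$-Lipschitz activations $\sigma_i$ and $\sum_i|a_i|\le B$. Its width is unrestricted.

**Definition 1.2 (Random-walk examples).** Let $\mathcal D$ be a distribution of pairs $(x,y)\in\mathbb R^d\times\mathbb R$ with $x\sim N(0,I)$, and let $\rho\in(0,1)$ be known. The learner observes one sequence $(x_0,y_0),(x_1,y_1),\dots$, where
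$$x_0\sim N(0,I),\qquad x_{i+1}=\rho x_i+\sqrt{1-\rho^2}\,\xi_i,$$
and the $\xi_i$ are independent standard Gaussians. Given the inputs, the labels are independent, and $y_i$ has the law of $y$ given $x=x_i$. Errors are measured on a fresh example from $\mathcal D$.

Let $\|\cdot\|$ denote the $L_2(\mathcal D)$ norm on functions of $(x,y)$, and put
$$\mathsf T(\epsilon)=\mathrm{poly}\big(d,1/\epsilon,1/(1-\rho)\big)\cdot\rho^{-O(1/\epsilon^2)}.$$
Running times include reading the sequence, and $\epsilon\in(0,1/2)$ throughout.

**Theorem 1.3 (Main result).** *Suppose $\mathbf E[y^4]\le B^4$. There is an algorithm that runs in time $\mathsf T(\epsilon)$ on random-walk examples and, with probability at least $9/10$, outputs a hypothesis $h$ with*
$$\|h-y\|\le\inf_{g\in\mathcal N_B}\|g-y\|+\epsilon B.$$
*The same holds for $\mathcal N_{B,r}$ in time $\mathsf T(\epsilon)\binom{n+r}{r}^{O(1)}$, where $n=\lceil16/\epsilon^2\rceil$.*

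For Boolean labels, a *halfspace* is a function $\mathrm{sign}(w\cdot x-\theta)$ or a constant $\pm1$. A *weight-$W$ majority of halfspaces* is a function $\mathrm{sign}(\sum_i a_ic_i)$, where the $c_i$ are halfspaces, the $a_i$ are integers with $\sum_i|a_i|\le W$, and the sum is never zero. An intersection of $k$ halfspaces is such a function with $W=2k-1$.

**Theorem 1.4 (Classification).** *Let $y\in\{\pm1\}$, and let $\mathrm{opt}$ be the least misclassification error in the class considered. From random-walk examples, with probability at least $9/10$, one can learn*

1. *halfspaces to error $\mathrm{opt}+\epsilon$ in time $\mathsf T(\epsilon)$;*
2. *weight-$W$ majorities of halfspaces to error $(2W+1)\mathrm{opt}+\epsilon$ in time $\mathsf T(\epsilon/W)$.*

For $\rho\ge1/2$, the exponential factor in $\mathsf T(\epsilon)$ is $\exp(O((1-\rho)/\epsilon^2))$. It is therefore polynomial whenever $1-\rho=O(\epsilon^2\log(d/\epsilon))$. Our lower bounds show that this is the right threshold.

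**Theorem 1.5 (Lower bounds, informal).** *For the problems in Theorems 1.3 and 1.4(1):*

1. *Assuming LWE, no $\mathrm{poly}(d,1/\epsilon)$-time algorithm exists at $\rho=1-\epsilon^{2-c}$, for any constant $c\in(0,2)$.*
2. *When $d$ is large, tests of low degree in the labels need $\exp(\Omega((1-\rho)/\epsilon^2))$ examples to detect that there is anything to learn.*

Finally, the method applies to the Boolean random-walk model, where each step rerandomizes one uniformly chosen coordinate of $x\in\{\pm1\}^d$. Write $\chi_S(x)=\prod_{i\in S}x_i$.

**Theorem 1.6 (Heavy Fourier coefficients).** *Given labels in $[-1,1]$ along this walk, one can list all $S$ with $|\mathbf E[y\chi_S(x)]|\ge\theta$, with probability $1-\delta$, in time $\mathrm{poly}(d,1/\theta,1/\delta)$. The list may contain other sets. Consequently, weight-$W$ majorities of parities are learnable to error $\epsilon$ in time $\mathrm{poly}(d,W,1/\epsilon)$.*

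Jackson and Wimmer [JW14] raised the question of learning this class efficiently in this model, and obtained quasi-polynomial time.

**Remark 1.7 (Scope).** For a positive combination $f$ of bias-free ReLUs with coefficient sum $B$, we have $\|f\|\ge B/\sqrt{2\pi}$. So the scale $\epsilon B$ agrees with the relative error used in [DDWZ26]. Our learners are improper, and they output explicit circuits. We do not address signed bias-free networks under *independent* examples.

### 1.2 Technical Overview

Let $T_k$ be the order-$k$ Hermite tensor of the regression function $\mathbf E[y\mid x]$. Polynomial regression of degree $n=O(1/\epsilon^2)$ would solve our problem, but $T_n$ has $d^n$ entries. Like [DK25, DDWZ26], we compress $T_k$ one index at a time. At index $t$, this requires a positive semidefinite matrix of bounded trace that tells us which directions of $(\mathbb R^d)^{\otimes t}$ to keep.

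#### 1.2.1 Positivity from Pairs

For a positive network, $T_{2t}$ is proportional to $\sum_i a_iw_i^{\otimes t}(w_i^{\otimes t})^\top$, which is such a matrix. With signs or arbitrary labels, this structure is lost.

Two examples with correlation $\alpha$ restore it. Write their inputs as $\sqrt\alpha u+\sqrt{1-\alpha}z$ and $\sqrt\alpha u+\sqrt{1-\alpha}z'$, and let $H_t$ be the Hermite tensor of order $t$. For *every* labeling,
$$\mathbf E\big[yy'H_t(z)H_t(z')^\top\big]=\sum_{k\ge t}\binom kt(1-\alpha)^t\alpha^{k-t}\,T_k^{(t)}T_k^{(t)\top},$$
where $T_k^{(t)}$ is $T_k$ viewed as a $d^t\times d^{k-t}$ matrix. The sum is positive semidefinite and has bounded trace. Truncating it to its top eigenspace changes $T_k$ by a matrix of small operator norm. Such a change is nearly invisible to any tensor $w^{\otimes k}$, and hence to any network.

#### 1.2.2 Reaching Polynomial Degree

Two exponential losses must be avoided. First, at a fixed $\alpha$, the binomial weight above is exponentially small for most $t$. But a walk provides all the correlations $\rho,\rho^2,\rho^3,\dots$. We use a different lag for each index, so that $\alpha\approx1-t/k$. The weight is then at least $\rho^k/(k+1)$, and this is the only source of the factor $\rho^{-O(1/\epsilon^2)}$.

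Second, the efficiently computable estimator of $H_t$ in [DK25, DDWZ26] comes with a variance bound of $2^{O(t)}$. We instead split $z$ into a sum of $n^2$ independent Gaussians and add up their ordered tensor products. This estimator is unbiased, has second moment at most $2$ in every direction, and can be compressed by dynamic programming.

### 1.3 Related Work

**Independent examples.** Recursive compression of moment tensors is due to Li and Liu [LL22] and Diakonikolas and Kane [DK25], and is a main tool of [DDWZ26]. Zheng [Zhe26] also treats arbitrary labels for positive networks, losing a factor $\widetilde O(k^3)$ in the approximation error. Signed bias-free networks are learnable in time $(dk/\epsilon)^{O(k)}$ [DK23].

**Queries.** Noiseless one-hidden-layer networks can be learned with queries [CKM21]. In the agnostic setting, [DKKTZ24] learns $r$-index models in time $\mathrm{poly}(d)\,O(r)^{\mathrm{poly}(1/\epsilon)}$, and gives evidence that *proper* learners cannot be fully polynomial. Theorem 1.3 attains their running time passively, already at $\rho=1/2$. Since queries can simulate a walk, our upper bounds also hold with queries.

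**Random walks.** The algorithm of [BMOS05] uses correlated pairs to estimate sums of squared Fourier coefficients, in the spirit of [GL89, KM93]. Our matrices are an analogue of those statistics that retains off-diagonal information. Gradient descent for juntas in this model is studied in [CMM26]. We know of no earlier algorithm for $\mathcal N_B$ from a Gaussian walk that improves on polynomial regression.

**Borrowed tools.** Sequential spectral truncation underlies the tensor-train SVD [Ose11] and matrix product state tomography [CPF+10]. Our truncation analysis follows the agnostic version of Bakshi et al. [BBK+25], where the required matrices come from copies of a quantum state. Our estimator discretizes Itô's representation of Hermite polynomials as iterated integrals. Section 3.2 uses calibrated multiaccuracy [GHK+23], the margin idea of [Jac97], and the mollification of [DKN10]. The LWE reduction adapts [GVV22].

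### 1.4 Paper Organization

Section 2 fixes notation. Section 3 derives the learners from a regression subroutine, which Section 4 implements. Section 5 combines them. Section 6 proves the lower bounds, and Section 7 treats the hypercube.

## 2 Notation and Preliminaries

We write $\|\cdot\|_F$, $\|\cdot\|_{\rm op}$ and $\|\cdot\|_*$ for the Frobenius, operator and nuclear norms. For an order-$k$ tensor $G$, the matrix $G^{(t)}$ has its rows indexed by the first $t$ indices of $G$. The function $\mathrm{clip}_M$ truncates to $[-M,M]$, and $\mathrm{sign}(0)=1$. Upper bounds count real arithmetic operations, with Gaussian sampling and symmetric eigendecomposition as primitives. In the LWE lower bound, the learner works with polynomially many bits of precision.

**Hermite tensors.** The tensor $\sqrt{k!}\,H_k(x)$ is a sum over the partitions of $[k]$ into singletons and pairs. Each singleton contributes a factor $x$, and each pair contributes a factor $-I$. The Hermite tensors of a function $f$ are $T_k=\mathbf E[f(x)H_k(x)]$.

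**Fact 2.1.** *The following hold under the standard Gaussian measure.*

1. *$\mathbf E[\langle A,H_k\rangle\langle A',H_l\rangle]=\mathbf 1\{k=l\}\langle\mathrm{Sym}A,\mathrm{Sym}A'\rangle$. Every $f\in L_2$ equals $\sum_k\langle T_k,H_k\rangle$.*
2. *If $f$ is Lipschitz, then $\mathbf E\|\nabla f\|^2=\sum_kk\|T_k\|_F^2$. If $f$ depends only on a subspace $U$, then $T_k\in U^{\otimes k}$.*
3. *Let $b_{k,t}(\alpha)=\binom kt(1-\alpha)^t\alpha^{k-t}$. For symmetric $T$,*
$$\big\langle T,H_k(\sqrt{1-\alpha}\,z+\sqrt\alpha\,u)\big\rangle=\sum_{t=0}^k\sqrt{b_{k,t}(\alpha)}\,\big\langle T,H_t(z)\otimes H_{k-t}(u)\big\rangle.$$

For $T=w^{\otimes k}$, part 3 is the addition formula for Hermite polynomials. It extends by linearity, since these tensors span the symmetric ones.

**Definition 2.2.** The class $\mathcal P_{n,K}$ consists of the polynomials of degree at most $n$ whose Hermite tensors $G_k$ satisfy
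$$\sum_{k=2}^n\max_{1\le t<k}\|G_k^{(t)}\|_*\le K.$$

The left side is a seminorm, and $\mathcal P_{n,K}$ is closed under multiplication by scalars in $[-1,1]$.

**Definition 2.3 (cf. [DK25]).** A *recursive projection of width $D$* is given by matrices $\phi_1,\phi_2,\dots$, each with at most $D$ rows, the rows being orthonormal. It defines
$$\Phi_0=1,\qquad\Psi_t=\Phi_{t-1}\otimes I_d,\qquad\Phi_t=\phi_t\Psi_t.$$

Both $\Phi_t$ and $\Psi_t$ act on $(\mathbb R^d)^{\otimes t}$ and have orthonormal rows. The matrix $\Psi_t$ has at most $Dd$ rows.

**Lemma 2.4 (Independent segments).** *From $N\big(L+1+O(\log(Nd/\delta)/(1-\rho))\big)$ consecutive examples, one can extract $N$ segments of $L+1$ examples each. Their joint law is within total variation distance $\delta$ of that of $N$ independent walks.*

*Proof.* Start each segment $\Delta$ steps after the previous one ends, where $\rho^{2\Delta}\le\delta^2/(2Nd)$. Given the earlier segments, its first input has law $N(\rho^\Delta x,(1-\rho^{2\Delta})I)$, where $x\sim N(0,I)$ is the last input kept. The expected KL divergence of this law from $N(0,I)$ is $-\frac d2\ln(1-\rho^{2\Delta})\le d\rho^{2\Delta}$. The chain rule and Pinsker's inequality finish the proof. ∎

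We therefore describe all algorithms as drawing fresh independent segments. A segment gives a single example, or a pair of examples with correlation $\rho^j$ for any $j\le L$.

## 3 Agnostic Learning via Compressed Regression

This section uses the following subroutine as an oracle.

**Assumption 1 (Compressed regression).** Let $|y|\le1$, $n\ge2$, $K\ge1$ and $\eta,\delta\in(0,1)$. The procedure $\mathsf{CR}(n,K,\eta,\delta)$ outputs a circuit $p$ such that, with probability at least $1-\delta$,
$$\|y-p\|^2\le\|y-g\|^2+\eta\qquad\text{for all }g\in\mathcal P_{n,K}.$$

### 3.1 Networks

**Proposition 3.1.** *The guarantee of Theorem 1.3 for $\mathcal N_{B,r}$ is achieved by one call to $\mathsf{CR}$ with $n=\lceil16/\epsilon^2\rceil$, $K=\sqrt{n\binom{n+r}r}$ and $\eta=\Theta(\epsilon^4)$.*

*Proof.* Rescale so that $B=1$. Let $g=\sum_ig_i\in\mathcal N_{1,r}$, and let $g_{\le n}$ be its Hermite truncation to degree $n$. Fact 2.1(2) and the triangle inequality give $\|g-g_{\le n}\|\le1/\sqrt n\le\epsilon/4$.

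Let $G_k$ be a Hermite tensor of $g_i$, with $k\le n$. The columns of $G_k^{(t)}$ are symmetric tensors over a space of dimension at most $r$, so its rank is at most $\binom{n+r}r$. Hence $\|G_k^{(t)}\|_*\le\binom{n+r}r^{1/2}\|G_k\|_F$. Also $\sum_{k=2}^n\|G_k\|_F\le(n\,\mathbf E\|\nabla g_i\|^2)^{1/2}$ by Cauchy–Schwarz. Summing over $i$ shows that $g_{\le n}\in\mathcal P_{n,K}$.

Put $M=8/\epsilon$ and $\bar y=\mathrm{clip}_M(y)$. Then $\|y-\bar y\|^2\le\mathbf E[y^4]/M^2\le(\epsilon/8)^2$. Run $\mathsf{CR}$ on the labels $\bar y/M$ with $\eta=(\epsilon/4M)^2$, and output $h=Mp$. Comparing with $g_{\le n}/M$ gives $\|h-\bar y\|\le\|g_{\le n}-\bar y\|+\epsilon/4$. Therefore
$$\|h-y\|\le\|g-y\|+2\cdot\frac\epsilon8+\frac\epsilon4+\frac\epsilon4.\qquad∎$$

### 3.2 Halfspaces and Their Majorities

**Proposition 3.2.** *Part 1 of Theorem 1.4 is achieved by $O(1/\gamma^2)$ calls to $\mathsf{CR}$ with $n=O(1/\gamma^2)$, $K=\sqrt n$ and $\eta=\gamma^2/16$, where $\gamma=\epsilon/3$. Part 2 is achieved in the same way with $\gamma=\epsilon/(3W)$. The remaining work is polynomial.*

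We first approximate halfspaces, and then build a bounded predictor whose residual is uncorrelated with the approximations.

**Lemma 3.3.** *There is $n=O(1/\gamma^2)$ such that every halfspace $c$ has some $g\in\mathcal P_{n,\sqrt n}$ with $\|g\|\le1$ and $\mathbf E|c-g|\le\gamma$.*

*Proof.* Constants approximate themselves, so let $c=\mathrm{sign}(w\cdot x-\theta)$ with $\|w\|=1$. Let $\tau$ have density proportional to $(\sin(\tau/4)/\tau)^4$. This density has a finite first moment, and its Fourier transform is supported in $[-1,1]$. Define
$$\psi(v)=\mathbf E_\tau\,\mathrm{sign}(v-\theta-\tau/\lambda).$$
Since the Gaussian density is bounded, $\mathbf E|c(x)-\psi(w\cdot x)|=O(1/\lambda)$. Choose $\lambda=O(1/\gamma)$ with $\lambda\ge1/\gamma$ so that this is at most $\gamma/2$.

The function $\psi$ is bounded by $1$ and has spectrum in $[-\lambda,\lambda]$. Bernstein's inequality gives $|\psi^{(k)}|\le\lambda^k$. Its Hermite coefficients thus satisfy
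$$|\widehat\psi_k|=\frac{|\mathbf E\,\psi^{(k)}|}{\sqrt{k!}}\le\Big(\frac{e\lambda^2}k\Big)^{k/2}\le2^{-k}\qquad\text{for }k\ge n:=\lceil4e\lambda^2\rceil.$$
Let $g$ be the degree-$n$ truncation of $\psi(w\cdot x)$. The truncation error is at most $2^{-n}\le\gamma/2$, and $\|g\|\le1$. The Hermite tensors of $g$ are $\widehat\psi_kw^{\otimes k}$, and $\sum_{k=2}^n|\widehat\psi_k|\le\sqrt n$. ∎

**Lemma 3.4.** *With $O(1/\gamma^2)$ calls to $\mathsf{CR}$, one can find $h:\mathbb R^d\to[-1,1]$ such that $|\mathbf E[(y-h)g]|\le\gamma$ for $g=\mathrm{sign}(h)$ and for all $g\in\mathcal P_{n,K}$ with $\|g\|\le1$. The success probability is at least $19/20$.*

*Proof.* Start with $h=0$. In each round, run $\mathsf{CR}$ on the labels $(y-h(x))/2$ with $\eta=\gamma^2/16$, and call the output $p$. Form the three candidates
$$\mathrm{clip}_1(h+2p),\qquad\mathrm{clip}_1(h\pm\gamma\,\mathrm{sign}(h)).$$
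Estimate their squared losses, and that of $h$, to within $\gamma^2/16$. Move to a candidate whose estimated improvement is at least $\gamma^2/2$. If there is none, stop. We give each call and estimate failure probability $O(\gamma^2)$, with a small enough constant.

Each move lowers the true loss by at least $3\gamma^2/8$, so there are at most $3/\gamma^2$ moves. Suppose the conclusion fails for some $g$. Then, for one choice of sign,
$$\|y-h\mp\gamma g\|^2\le\|y-h\|^2-\gamma^2.$$
Clipping does not increase the loss. If $g=\mathrm{sign}(h)$, a candidate thus improves by at least $\gamma^2$. If $g\in\mathcal P_{n,K}$, the first candidate improves by at least $\gamma^2-4\eta=3\gamma^2/4$. In either case the procedure does not stop. ∎

*Proof of Proposition 3.2.* Output $\mathrm{sign}(h)$. Since $|y-h|\le2$, the two lemmas give $|\mathbf E[(y-h)c]|\le3\gamma$ for every halfspace $c$. Hence
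$$\mathbf E[y\,\mathrm{sign}(h)]\ge\mathbf E|h|-\gamma\ge\mathbf E[hc]-\gamma\ge\mathbf E[yc]-4\gamma.$$
The error of $\mathrm{sign}(h)$ therefore exceeds that of $c$ by at most $2\gamma$.

Now let $F=\mathrm{sign}(A)$ with $A=\sum_ia_ic_i$. We have $1\le|A|\le W$, and $A(F-h)\ge0$ pointwise. Thus
$$\Pr[\mathrm{sign}(h)\ne F]\le\mathbf E|F-h|\le\mathbf E[A(F-h)]\le3W\gamma+2W\Pr[y\ne F].\tag{1}$$
Adding $\Pr[y\ne F]$ proves part 2. ∎

## 4 Efficient Compressed Regression

**Proposition 4.1.** *Assumption 1 can be implemented from random-walk examples in time*
$$\mathrm{poly}\big(d,n,K,1/\eta,1/\delta,1/(1-\rho),\rho^{-n}\big).$$

Throughout this section, $f(x)=\mathbf E[y\mid x]$, and $T_k$ denotes its Hermite tensors. Since $|y|\le1$, we have $\sum_k\|T_k\|_F^2\le1$.

### 4.1 Positive Semidefinite Matrices from Pairs

Let $(x,y)$ and $(x',y')$ be examples at lag $L$, and put $\alpha=\rho^L$. Draw $\nu\sim N(0,I)$ and set
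$$u=\frac{\sqrt\alpha\,(x+x')}{1+\alpha}+\sqrt{\frac{1-\alpha}{1+\alpha}}\,\nu,\qquad z=\frac{x-\sqrt\alpha\,u}{\sqrt{1-\alpha}},\qquad z'=\frac{x'-\sqrt\alpha\,u}{\sqrt{1-\alpha}}.\tag{2}$$
Then $u$ is standard Gaussian, with $\mathbf E[ux^\top]=\mathbf E[ux'^\top]=\sqrt\alpha I$. It follows by computing covariances that $u,z,z'$ are independent standard Gaussians.

**Lemma 4.2.** *View $H_t$ as a vector, and let $R_t(\alpha)=\mathbf E[yy'H_t(z)H_t(z')^\top]$. Then*
$$R_t(\alpha)=\sum_{k\ge t}b_{k,t}(\alpha)\,T_k^{(t)}T_k^{(t)\top}.$$
*In particular, $R_t(\alpha)\succeq0$ and $\mathrm{tr}\,R_t(\alpha)\le1$.*

*Proof.* Given $u,z,z'$, the mean of $yy'$ is $f(x)f(x')$. Given $u$, the vectors $z$ and $z'$ are independent. Hence $R_t(\alpha)=\mathbf E[F(u)F(u)^\top]$, where
$$F(u)=\mathbf E_z\big[f(\sqrt{1-\alpha}\,z+\sqrt\alpha\,u)H_t(z)\big]=\sum_{k\ge t}\sqrt{b_{k,t}(\alpha)}\;T_k^{(t)}H_{k-t}(u).$$
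The second equality uses Fact 2.1(1), Fact 2.1(3) and the symmetry of $T_k$. Terms with different $k$ are orthogonal. The matrix $\mathbf E[H_{k-t}H_{k-t}^\top]$ is the symmetrizer, which fixes the rows of $T_k^{(t)}$. This gives the formula. The trace bound follows from $b_{k,t}\le1$. ∎

**Lemma 4.3 (Choice of lag).** *For $1\le t<k\le n$, let $L(k,t)$ be the least positive integer $L$ with $\rho^L\le1-t/k$. Then $L(k,t)\le1+(\ln n)/(1-\rho)$, and*
$$R_t(\rho^{L(k,t)})\succeq\kappa\,T_k^{(t)}T_k^{(t)\top},\qquad\kappa:=\frac{\rho^n}{2n}.$$

*Proof.* The bound on the lag follows from $1-t/k\ge1/n$. By minimality, $\alpha=\rho^{L(k,t)}$ satisfies $\rho(1-t/k)\le\alpha\le1-t/k$. Therefore
$$b_{k,t}(\alpha)\ge\rho^{k-t}\binom kt\Big(\frac tk\Big)^t\Big(1-\frac tk\Big)^{k-t}\ge\frac{\rho^n}{k+1}\ge\kappa.$$
The middle step holds because $t$ is the mode of $\mathrm{Bin}(k,t/k)$. Now apply Lemma 4.2. ∎

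### 4.2 A Bounded-Variance Estimator for Hermite Tensors

Let $m=n^2$. A *seed* $\zeta=(\zeta_1,\dots,\zeta_m)$ consists of independent standard Gaussian vectors, with average $\bar\zeta$. For $z\in\mathbb R^d$, put $\xi_j=z/\sqrt m+\zeta_j-\bar\zeta$. Define $S_0=1$ and
$$S_t(z;\zeta)=\frac{m^{t/2}}{\sqrt{t!}\,\binom mt}\sum_{j_1<\dots<j_t}\xi_{j_1}\otimes\dots\otimes\xi_{j_t}.$$

**Lemma 4.4.** *For $t\le n$, the following hold.*

1. *$\mathbf E_\zeta S_t(z;\zeta)=H_t(z)$ for every $z$.*
2. *If $z\sim N(0,I)$, then $\mathbf E\langle A,S_t(z;\zeta)\rangle^2\le2\|A\|_F^2$ for every tensor $A$.*
3. *For a recursive projection of width $D$, the vector $\Psi_tS_t(z;\zeta)$ is computable in time $\mathrm{poly}(d,n,D)$.*

*Proof.* For fixed $z$, the $\xi_j$ are jointly Gaussian with mean $z/\sqrt m$. For $j\ne l$, the covariance of $\xi_j$ and $\xi_l$ is $-I/m$. By Wick's formula and the definition of $H_t$, every summand has expectation $m^{-t/2}\sqrt{t!}\,H_t(z)$. This proves part 1.

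If $z\sim N(0,I)$, the $\xi_j$ are independent standard Gaussians. The variables $\langle A,\xi_{j_1}\otimes\dots\otimes\xi_{j_t}\rangle$ are then orthogonal for distinct index sets, and each has second moment $\|A\|_F^2$. Hence
$$\mathbf E\langle A,S_t\rangle^2=\frac{m^t}{t!\binom mt}\|A\|_F^2=\prod_{i<t}\Big(1-\frac im\Big)^{-1}\|A\|_F^2.$$
Part 2 follows because $\prod_{i<t}(1-i/m)\ge1-t^2/(2m)\ge1/2$.

For part 3, let $a_{s,j}=\Phi_s\sum_{j_1<\dots<j_s\le j}\xi_{j_1}\otimes\dots\otimes\xi_{j_s}$. Then $a_{0,j}=1$, and for $s\ge1$,
$$a_{s,0}=0,\qquad a_{s,j}=a_{s,j-1}+\phi_s(a_{s-1,j-1}\otimes\xi_j).$$
Up to the normalizing constant, $\Psi_tS_t=\sum_{j=1}^ma_{t-1,j-1}\otimes\xi_j$. ∎

### 4.3 The Algorithm

> **Algorithm $\mathsf{CR}(n,K,\eta,\delta)$.**
>
> 1. Set $D=\lceil96n^3K^2/(\eta^2\rho^n)\rceil$ and $N=\lceil Cn^4D^4d^2/(\eta^2\delta)\rceil$, for a large absolute constant $C$.
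> 2. For each $k=0,\dots,n$, start a new recursive projection and do the following.
>    - **Compress.** For $t=1,\dots,k-1$, draw $N$ pairs at lag $L(k,t)$ and apply (2). Let $\widehat M_t$ be the symmetric part of the average of
>    $$X=yy'\,\big(\Psi_tS_t(z;\zeta)\big)\big(\Psi_tS_t(z';\zeta')\big)^\top,$$
>    with fresh independent seeds $\zeta,\zeta'$ for each pair. Let the rows of $\phi_t$ be the top $D$ eigenvectors of $\widehat M_t$, or all of them if there are fewer.
>    - **Estimate.** Put $A_k=\Psi_k$, or $A_0=1$ if $k=0$. Let $\widehat c_k$ be the average of $y\,A_kS_k(x;\zeta)$ over $N$ fresh examples and seeds.
>    - **Fix seeds.** Draw seeds $\zeta^{(1)},\dots,\zeta^{(N)}$ and define $p_k(x)=\frac1N\sum_l\langle\widehat c_k,A_kS_k(x;\zeta^{(l)})\rangle$.
> 3. Return $p=\sum_{k=0}^np_k$.

Each compression step is controlled by the following bound.

**Lemma 4.5 (Truncation).** *Let $M\succeq0$ with $\mathrm{tr}\,M\le1$, and let $\widehat M$ be symmetric with $\|\widehat M-M\|_{\rm op}\le1/D$. Let $\Pi$ project onto the top $D$ eigenvectors of $\widehat M$. If $\kappa FF^\top\preceq M$, then $\|(I-\Pi)F\|_{\rm op}\le\sqrt{3/(\kappa D)}$.*

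*Proof.* If the dimension is at most $D$, then $\Pi=I$. Otherwise $\lambda_{D+1}(M)\le1/D$, so $\lambda_{D+1}(\widehat M)\le2/D$ by Weyl's inequality. Hence
$$\kappa(I-\Pi)FF^\top(I-\Pi)\preceq(I-\Pi)M(I-\Pi)\preceq\frac3DI.\qquad∎$$

**Lemma 4.6.** *With probability at least $1-\delta/4$, the following holds for all $k\le n$. The orthogonal projection $Q_k=A_k^\top A_k$ satisfies, for every order-$k$ tensor $G$,*
$$|\langle G,(I-Q_k)T_k\rangle|\le\frac\eta{4K}\max_{1\le t<k}\|G^{(t)}\|_*.$$
*For $k\le1$, we have $Q_k=I$ and the right side is read as zero.*

*Proof.* Fix $k$ and $t$, and condition on $\Psi_t$. By Lemma 4.4(1), the mean of $X$ is
$$M_t=\Psi_tR_t(\rho^{L(k,t)})\Psi_t^\top.$$
This matrix is positive semidefinite and has trace at most $1$.

The pairs $(z,\zeta)$ and $(z',\zeta')$ are independent, and $|yy'|\le1$. Applying Lemma 4.4(2) to the rows of $\Psi_t$ gives $\mathbf E\|X\|_F^2\le(2Dd)^2$. By Markov's inequality, $\|\widehat M_t-M_t\|_F\le1/D$ except with probability $4D^4d^2/N$. We take a union bound over the at most $n^2$ pairs $(k,t)$.

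Lemma 4.3 allows us to apply Lemma 4.5 with $F=\Psi_tT_k^{(t)}$. We obtain
$$\big\|(I-\phi_t^\top\phi_t)\Psi_tT_k^{(t)}\big\|_{\rm op}\le\sqrt{\frac3{\kappa D}}\le\frac\eta{4nK}.\tag{3}$$
Let $P_t=\Phi_t^\top\Phi_t\otimes I^{\otimes(k-t)}$, so that $P_0=I$ and $P_{k-1}=Q_k$. Then
$$\big((P_{t-1}-P_t)T_k\big)^{(t)}=\Psi_t^\top(I-\phi_t^\top\phi_t)\Psi_tT_k^{(t)}.$$
By (3) and the duality of the nuclear and operator norms,
$$|\langle G,(P_{t-1}-P_t)T_k\rangle|\le\frac\eta{4nK}\|G^{(t)}\|_*.$$
Sum over $t=1,\dots,k-1$. ∎

### 4.4 Proof of Proposition 4.1

Condition on the event of Lemma 4.6. We first analyze the ideal output
$$\bar p=\sum_{k\le n}\langle Q_kT_k,H_k\rangle.$$
Let $e=\sum_{k>n}\|T_k\|_F^2$. Since $T_k$ is symmetric and symmetrization is a contraction,
$$\|f-\bar p\|^2\le e+\sum_{k\le n}\|(I-Q_k)T_k\|_F^2\le1.\tag{4}$$
Let $g\in\mathcal P_{n,K}$ have Hermite tensors $G_k$. Since $Q_k$ is an orthogonal projection,
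$$\|T_k-G_k\|_F^2\ge\|(I-Q_k)(T_k-G_k)\|_F^2\ge\|(I-Q_k)T_k\|_F^2-2\langle G_k,(I-Q_k)T_k\rangle.$$
Sum over $k$, add $e$, and use (4) and Lemma 4.6. This gives
$$\|f-\bar p\|^2\le\|f-g\|^2+\eta/2.\tag{5}$$

It remains to compare $p$ with $\bar p$. Put $\eta'=\eta/(20(n+1))$ and $c_k=A_kT_k$.

- By Lemma 4.4, $\widehat c_k$ is unbiased for $c_k$, and $\mathbf E\|\widehat c_k-c_k\|_2^2\le2Dd/N$.
- Given $\widehat c_k$ with $\|\widehat c_k\|_2\le2$, the mean of $p_k$ over the seeds is $\langle A_k^\top\widehat c_k,H_k\rangle$. The expected squared $L_2$ distance of $p_k$ from this mean is at most $8/N$.

We have $\|c_k\|_2\le1$. By Markov's inequality and the choice of $N$, both errors are at most $\eta'$ for every $k$, except with probability $\delta/4$. Thus $\|p-\bar p\|\le2(n+1)\eta'=\eta/10$. Together with (4) and (5), this yields
$$\|f-p\|^2\le\|f-g\|^2+\eta.$$
Adding $\|y-f\|^2$ to both sides gives the guarantee of Assumption 1.

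The algorithm uses $O(n^2N)$ segments, of the length given in Lemma 4.3. Lemma 2.4 supplies them with total variation error $\delta/2$. By Lemma 4.4(3), the algorithm and the evaluation of $p$ both take time $\mathrm{poly}(d,n,D,N)$, apart from reading the sequence. ∎

## 5 Putting Everything Together: Proofs of Theorems 1.3 and 1.4

Use the implementation of Proposition 4.1 in Proposition 3.1. The degree is $n=O(1/\epsilon^2)$, and all other parameters are polynomial in $1/\epsilon$ and $\binom{n+r}r$. For $r=1$, this binomial coefficient equals $n+1$. The stated running times in Theorem 1.3 follow.

For Theorem 1.4, use the same implementation in Proposition 3.2. The labels $(y-h(x))/2$ in each round form a valid labeling of fresh segments. Each round adds one output of $\mathsf{CR}$ and a constant number of gates to the circuit for $h$. The total time is therefore $\mathsf T(\gamma)$, with $\gamma=\epsilon/3$ or $\gamma=\epsilon/(3W)$. ∎

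## 6 Lower Bounds

Both bounds concern distinguishing periodic labels from uniformly random signs. We first check that a learner can do so.

**Lemma 6.1.** *Let $\epsilon\le1/40$, $y\in\{\pm1\}$, and $0<\lambda\le B:=1/(40\epsilon)$. Suppose $\mathbf E[y\sin(\lambda w\cdot x)]\ge1/3$ for a unit vector $w$. Then the guarantee of Theorem 1.3 implies $\|h-y\|\le0.97$, and that of Theorem 1.4(1) implies error at most $1/2-\epsilon$.*

*Proof.* The function $g=\frac13\sin(\lambda w\cdot x)$ lies in $\mathcal N_B$ and satisfies $\|g-y\|^2\le8/9$. Since $\epsilon B=1/40$, the first claim follows. For the second, use
$$\sin(\lambda\,\mathrm{clip}_3(v))=\frac\lambda2\int_{-3}^3\cos(\lambda\theta)\,\mathrm{sign}(v-\theta)\,d\theta.$$
At $v=w\cdot x$, the left side has correlation at least $0.32$ with $y$. The right side has total weight at most $3\lambda$. So some halfspace has correlation at least $1/(10\lambda)\ge4\epsilon$ with $y$, and $\mathrm{opt}\le1/2-2\epsilon$. ∎

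If the labels are independent uniform signs, every hypothesis has $\|h-y\|\ge1$ and error $1/2$. Evaluating the hypothesis on fresh examples, after clipping it to $[-1,1]$, distinguishes the two cases.

### 6.1 Cryptographic Hardness

**Assumption 2 (Binary-secret LWE).** There are a polynomially bounded modulus $q\ge200d$ and an integer noise distribution with $\Pr[|e|>q/200]\le1/100$ for which the following holds. For uniform $s\in\{0,1\}^d$, no polynomial-time algorithm distinguishes polynomially many samples
$$(a,\;b=a\cdot s+e\bmod q),\qquad a\text{ uniform in }\mathbb Z_q^d,$$
from uniform samples with constant advantage.

This follows from standard LWE with polynomial modulus [Mic18].

**Theorem 6.2.** *Fix $c\in(0,2)$. Under Assumption 2, no $\mathrm{poly}(d,1/\epsilon)$-time algorithm achieves the guarantee of Theorem 1.3 or Theorem 1.4(1) at $\rho=1-\epsilon^{2-c}$.*

*Proof.* Put $\epsilon=(80\pi d)^{-2/c}$ and $\Lambda=\sqrt{d/(1-\rho)}$. We turn the $i$-th sample $(a_i,b_i)$ into a step of the walk.

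Draw $\nu_i$ uniformly from $[0,1)^d$. Then $u_i=(a_i+\nu_i)/q$ is uniform on the torus $\mathbb R^d/\mathbb Z^d$. Sample $x_i$ from $N(\rho x_{i-1},(1-\rho^2)I)$, conditioned on $\Lambda x_i\equiv u_i\pmod{\mathbb Z^d}$. For $i=0$, use $N(0,I)$ instead. This requires only one-dimensional discrete Gaussian sampling. Let $y_i\in\{\pm1\}$ have mean $\sin(2\pi b_i/q)$.

In a true walk, each coordinate of $\Lambda x_i$ has conditional variance at least $d$ given the past. By Poisson summation, $\Lambda x_i\bmod\mathbb Z^d$ is then within total variation distance $e^{-\Omega(d)}$ of uniform. Polynomially many simulated steps are therefore exponentially close to a true walk.

If the $b_i$ are uniform, the labels are independent uniform signs. Otherwise, fix $s\ne0$. The label $y_i$ depends only on fresh randomness and on $a_i$, which is a function of $x_i$. Thus Definition 1.2 applies. Put $w=s/\|s\|$ and $\lambda=2\pi\Lambda\|s\|$, so that $2\pi\le\lambda\le1/(40\epsilon)$. Modulo $2\pi$,
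$$\frac{2\pi b_i}q=\lambda w\cdot x_i+\frac{2\pi(e_i-s\cdot\nu_i)}q.$$
The last term has magnitude at most $0.063$ with probability at least $0.99$. Hence
$$\mathbf E[y\sin(\lambda w\cdot x)]\ge\tfrac12(1-e^{-2\lambda^2})-0.063-0.02>\tfrac13.$$
By Lemma 6.1, the learner yields a polynomial-time distinguisher. ∎

### 6.2 A Matching Low-Degree Bound

Let $\epsilon\le1/40$ and $\lambda=1/(40\epsilon)$. Under $\mathbb Q$, a walk of $N$ examples has independent uniform signs as labels. Under $\mathbb P$, a uniform unit vector $w$ is drawn, and the labels $y_i\in\{\pm1\}$ have mean $\sin(\lambda w\cdot x_i)$. The hypothesis of Lemma 6.1 holds for every $w$.

**Theorem 6.3.** *Suppose $\mu:=N\exp\big(-\frac{1-\rho}{6400\epsilon^2}\big)\le1/2$. Let $\varphi\in L_2(\mathbb Q)$ have degree at most $\ell$ in the labels and arbitrary dependence on the inputs. Then*
$$(\mathbf E_{\mathbb P}\varphi-\mathbf E_{\mathbb Q}\varphi)^2\le\big(2\mu+2(N+1)^\ell e^{-d/8}\big)\,\mathrm{Var}_{\mathbb Q}\varphi.$$

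*Proof.* The likelihood ratio is $\mathbf E_w\prod_i(1+y_i\sin(\lambda w\cdot x_i))$. Expand it in monomials of the labels. By Cauchy–Schwarz, it suffices to bound
$$\sum_{1\le|J|\le\ell}\mathbf E_{w,w'}\,\mathbf E_x\prod_{i\in J}\sin(\lambda w\cdot x_i)\sin(\lambda w'\cdot x_i),\tag{6}$$
where $w'$ is an independent copy of $w$. The event $|w\cdot w'|>1/2$ has probability at most $2e^{-d/8}$. It contributes at most $2(N+1)^\ell e^{-d/8}$ to (6).

Suppose $|w\cdot w'|\le1/2$. The Toeplitz matrix $(\rho^{|i-j|})$ has least eigenvalue at least $(1-\rho)/(1+\rho)$, the minimum of its symbol. So the Gaussian vector $(w\cdot x_i,w'\cdot x_i)_{i\in J}$ has covariance at least $\frac{1-\rho}4I$.

The product in (6) is an average of unimodular multiples of complex exponentials of this vector. Their frequencies lie in $\{\pm\lambda\}^{2|J|}$. Its expectation therefore has magnitude at most $\exp(-\lambda^2(1-\rho)|J|/4)$. Summing over $J$ gives at most $\sum_{j\ge1}\mu^j\le2\mu$. ∎

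Theorems 6.2 and 6.3 are the formal versions of Theorem 1.5.

## 7 The Hypercube: Proof of Theorem 1.6

Assume $d\ge2$ and $\theta\le1/2$. A step is a uniform pair $a=(i,\beta)\in[d]\times\{\pm1\}$, and it multiplies coordinate $i$ by $\beta$. When the walk does not move, the learner draws $i$ itself. Segments separated by $O(d\log(Nd/\delta))$ steps are independent up to total variation distance $\delta$, because all coordinates are rerandomized in between.

**Compression.** Put $\chi_S(a)=\beta$ if $i\in S$, and $\chi_S(a)=1$ otherwise. In $\mathbb R^{2d}$, with standard basis $(e_a)$, define
$$v_S=(2d)^{-1/2}\sum_a\chi_S(a)e_a,\qquad Z(a_1,\dots,a_t)=(2d)^{t/2}e_{a_1}\otimes\dots\otimes e_{a_t}.$$
Then $v_S$ is a unit vector, $\mathbf E[ZZ^\top]=I$, and $\mathbf E[Z\prod_j\chi_S(a_j)]=v_S^{\otimes t}$.

Let $\widehat f(S)=\mathbf E[y\chi_S(x)]$. On a segment of $2t$ steps, the conditional mean of $y_0y_{2t}$ given the steps is $\sum_S\widehat f(S)^2\prod_j\chi_S(a_j)$. Hence
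$$\mathbf E\big[y_0y_{2t}\,Z(a_1,\dots,a_t)Z(a_{t+1},\dots,a_{2t})^\top\big]=\sum_S\widehat f(S)^2v_S^{\otimes t}(v_S^{\otimes t})^\top.\tag{7}$$
This matrix is positive semidefinite and has trace at most $1$.

Let $m=\lceil Cd\ln(d/\theta)\rceil$ for a large constant $C$, and let $D=\lceil12m^2/\theta^2\rceil$. Build a recursive projection over $\mathbb R^{2d}$ for $t=1,\dots,m$, as in Section 4.3, using (7) in place of $R_t$. The two copies of $Z$ are independent, so each compressed sample has expected squared Frobenius norm at most $(2Dd)^2$. Polynomially many segments thus give accuracy $1/D$ at every step.

Fix $S$ with $|\widehat f(S)|\ge\theta$. Apply Lemma 4.5 with $\kappa=\theta^2$ and $F=\Psi_tv_S^{\otimes t}$, and telescope as in Lemma 4.6. This gives
$$\|(I-\Phi_m^\top\Phi_m)v_S^{\otimes m}\|_F\le m\sqrt{3/(\theta^2D)}\le1/2.$$

**Decoding.** It follows that some coordinate $\varphi$ of $\Phi_mZ(a_1,\dots,a_m)$ has correlation at least $1/(2\sqrt D)$, in magnitude, with $\prod_j\chi_S(a_j)$. Also $\mathbf E\varphi^2=1$. Clip $\varphi$ at $4\sqrt D$ and divide by $4\sqrt D$. The resulting function $\widetilde\varphi$ takes values in $[-1,1]$ and has correlation at least $\tau=1/(16D)$ in magnitude.

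Draw the indices $i_1,\dots,i_m$ at random, and view $\widetilde\varphi$ as a function of the bits $\beta_1,\dots,\beta_m$. With probability at least $\tau/2$, its Fourier coefficient at $J=\{j:i_j\in S\}$ has magnitude at least $\tau/2$. The indices cover $[d]$ except with probability $de^{-m/d}\le\tau/4$. When they do, $S=\{i_j:j\in J\}$.

We can evaluate $\widetilde\varphi$ ourselves at any point. The Goldreich–Levin algorithm [GL89, KM93] therefore lists all its coefficients of magnitude at least $\tau/2$ in polynomial time. Run it for every coordinate $\varphi$, with $O(\log(1/(\theta\delta))/\tau)$ independent index sequences. There are at most $1/\theta^2$ sets to find, so a union bound proves the first claim.

**Majorities of parities.** Put $\gamma=\epsilon/(2W)$ and start with $h=0$. Apply the first claim to the labels $(y-h(x))/2$ with $\theta=\gamma$. Estimate the listed coefficients of $y-h$ to within $\gamma/2$. If some estimate has magnitude at least $3\gamma/2$, replace $h$ by $\mathrm{clip}_1(h\pm\gamma\chi_S)$ with the matching sign, and repeat.

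Each update lowers the squared loss by at least $\gamma^2$, so there are at most $1/\gamma^2$ updates. At termination, all Fourier coefficients of $y-h$ have magnitude at most $2\gamma$. The argument for (1) then bounds the error of $\mathrm{sign}(h)$ by $2W\gamma=\epsilon$. ∎

## References

- [BBK+25] A. Bakshi, J. Bostanci, W. Kretschmer, Z. Landau, J. Li, A. Liu, R. O'Donnell, E. Tang. Learning the closest product state. arXiv:2411.04283.
- [BMOS05] N. Bshouty, E. Mossel, R. O'Donnell, R. Servedio. Learning DNF from random walks. JCSS, 2005.
- [CKM21] S. Chen, A. Klivans, R. Meka. Efficiently learning one hidden layer ReLU networks from queries. NeurIPS 2021.
- [CMM26] E. Cornacchia, D. Mikulincer, E. Mossel. The benefits of temporal correlations: SGD learns $k$-juntas from random walks efficiently. arXiv:2605.10237.
- [CPF+10] M. Cramer, M. Plenio, S. Flammia, et al. Efficient quantum state tomography. Nature Communications, 2010.
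- [DDWZ26] I. Diakonikolas, J. Diakonikolas, P. Wang, N. Zarifis. Learning positive linear combinations of ReLUs in fully polynomial time. arXiv:2610.32940.
- [DK23] I. Diakonikolas, D. Kane. Efficiently learning one-hidden-layer ReLU networks via Schur polynomials. 2023.
- [DK25] I. Diakonikolas, D. Kane. Implicit high-order moment tensor estimation and learning latent variable models. 2025.
- [DKKTZ24] I. Diakonikolas, D. Kane, V. Kontonis, C. Tzamos, N. Zarifis. Agnostically learning multi-index models with queries. arXiv:2312.16616.
- [DKKZ20] I. Diakonikolas, D. Kane, V. Kontonis, N. Zarifis. Algorithms and SQ lower bounds for PAC learning one-hidden-layer ReLU networks. COLT 2020.
- [DKN10] I. Diakonikolas, D. Kane, J. Nelson. Bounded independence fools degree-2 threshold functions. FOCS 2010.
- [DKR23] I. Diakonikolas, D. Kane, L. Ren. Near-optimal cryptographic hardness of agnostically learning halfspaces and ReLU regression under Gaussian marginals. ICML 2023.
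- [GGJKK20] S. Goel, A. Gollakota, Z. Jin, S. Karmalkar, A. Klivans. Superpolynomial lower bounds for learning one-layer neural networks using gradient descent. ICML 2020.
- [GHK+23] P. Gopalan, L. Hu, M. Kim, O. Reingold, U. Wieder. Loss minimization through the lens of outcome indistinguishability. ITCS 2023.
- [GL89] O. Goldreich, L. Levin. A hard-core predicate for all one-way functions. STOC 1989.
- [GVV22] A. Gupte, N. Vafa, V. Vaikuntanathan. Continuous LWE is as hard as LWE & applications to learning Gaussian mixtures. FOCS 2022.
- [Jac97] J. Jackson. An efficient membership-query algorithm for learning DNF with respect to the uniform distribution. JCSS, 1997.
- [JW14] J. Jackson, K. Wimmer. New results for random walk learning. JMLR, 2014.
- [KM93] E. Kushilevitz, Y. Mansour. Learning decision trees using the Fourier spectrum. SIAM J. Comput., 1993.
- [LL22] J. Li, A. Liu. Clustering mixtures with almost optimal separation in polynomial time. STOC 2022.
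- [LZZ24] S. Li, I. Zadik, M. Zampetakis. On the hardness of learning one hidden layer neural networks. arXiv:2410.03477.
- [Mic18] D. Micciancio. On the hardness of learning with errors with binary secrets. Theory of Computing, 2018.
- [Ose11] I. Oseledets. Tensor-train decomposition. SIAM J. Sci. Comput., 2011.
- [Zhe26] Z. Zheng. Polynomial learning of positive ReLU networks under Gaussian inputs. arXiv:2610.25116.
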